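\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbf H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\title[The optimal damping order]{The optimal damping order for\\ smooth convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sigma$ be a smooth compactly supported measure on a smooth convex hypersurface in $\R^{d+1}$ with Gaussian curvature $\kappa$. For hypersurfaces of finite type we prove
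\[ |(\kappa^{z}\sigma)^\wedge(\xi)|\le C|\xi|^{-d/2}, \qquad \re z\ge \max\Big\{\frac12,\frac{d-2}4\Big\}, \]
in every dimension $d\ge2$, and we show that the threshold cannot be lowered. The finite type condition is not needed when $\re z>1/2$, and hence not at all when $d\ge5$. Lee and Oh had obtained the estimate on $\re z=1/2$ for analytic hypersurfaces when $d=2,3$, and with a logarithmic loss when $d=4$. We remove both the analyticity and the logarithm. We also prove the endpoint $L^2$ restriction and convolution estimates for the affine surface measure, and the maximal estimate with the optimal damping factor, for smooth convex hypersurfaces of finite type in all dimensions $d\ge 2$.
\end{abstract}

\maketitle

\section{Introduction}

The Fourier transform of a smooth measure on a hypersurface in $\R^{d+1}$ decays like $|\xi|^{-d/2}$ when the Gaussian curvature does not vanish. This underlies the Stein--Tomas theorem and the basic bounds for the associated convolution and maximal operators (see \cite{Stein}). Zeros of the curvature slow the decay. A standard remedy is to multiply the measure by a power of the curvature, and this paper determines which power is needed for convex hypersurfaces.

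Let $d\ge2$ and let $B_r\subset\R^d$ be the open ball of radius $r$ about the origin. Throughout, $\phi$ is a smooth convex function on $\overline{B_2}$ and $\psi\in C_c^\infty(B_{1/2})$. We write $\HH\phi=\det D^2\phi\ge0$. For $z=a+it$ with $a>0$ we put $\HH^z\phi=(\HH\phi)^z$, where $0^z=0$, and define
\[ (\sigma^z,f)=\int f(x,\phi(x))\,\HH^z\phi(x)\,\psi(x)\,dx. \]
The Gaussian curvature of the graph is a smooth positive multiple of $\HH\phi$, so either may serve as the damping factor. We say that $\phi$ has \emph{type at most $k$} if, for some $m_\circ>0$,
\begin{equation}\label{type}
\sum_{j=2}^k\frac1{j!}|(\theta\cdot\nabla)^j\phi(x)|\ge m_\circ, \qquad x\in\overline{B_1},\quad |\theta|=1,
\end{equation}
and that $\phi$ is of \emph{finite type} if this holds for some $k$.

\subsection{Damped oscillatory integrals}
The estimate in question is
\begin{equation}\label{opt}
|\widehat{\sigma^z}(\xi)|\le C|\xi|^{-d/2}.
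\end{equation}
Sogge and Stein \cite{SS} proved it for $z=2d$, without convexity. For convex $\phi$ of finite type, Cowling and Mauceri \cite{CM} lowered the order to $[(d+3)/2]$. Stationary phase suggests the order $1/2$, which is correct for curves of finite type \cite{KPV}. Cowling, Disney, Mauceri and M\"uller \cite{CDMM} obtained the decay $|\xi|^{-d/2}$ for convex $\phi$ of finite type and sufficiently smooth weights $0\le w\le\HH^{1/2}\phi$. However, $\HH^{1/2}\phi$ is usually not smooth, and an example in the same paper shows that \eqref{opt} can fail for $z=1/2$ when $d\ge5$. For the undamped integral see Bruna, Nagel and Wainger \cite{BNW}; for flat hypersurfaces see Carbery and Ziesler \cite{CZ}; for nonconvex phases in two variables see Gressman \cite{G1}.

The closest work to ours, and the strongest that we know of, is due to Lee and Oh \cite{LO}. For \emph{analytic} convex $\phi$ of finite type and $|\xi|\ge2$ they proved
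\begin{equation}\label{LO}
|\widehat{\sigma^{1/2+it}}(\xi)|\le C(1+|t|)^3
\begin{cases} |\xi|^{-d/2}, & d=2,3,\\ |\xi|^{-2}\log|\xi|, & d=4.\end{cases}
\end{equation}
Analyticity enters through the stationary set method of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}. This leaves three questions: whether analyticity is needed, whether the logarithm is needed, and what the right damping order is for $d\ge5$.

\subsection{Main result}
The following theorem answers all three.

\begin{thm}\label{main}
Let $d\ge2$ and $z=a+it$. Let $\phi$ be smooth and convex, and assume one of the following:
\begin{enumerate}
\item[(i)] $a>0$ and $\phi$ has type at most $k$;
\item[(ii)] $a>1/2$.
\end{enumerate}
Put $\beta=d/2$ if $a\ge1/2$, and $\beta=ad+(1-2a)d/k$ if $a<1/2$. Then
\begin{equation}\label{main-est}
|\widehat{\sigma^z}(\xi)|\le C\Big(\frac{1+|t|}{|\xi|}\Big)^{\gamma},\qquad \gamma=\min\{\beta,\,2a+1\},
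\end{equation}
with $C$ independent of $t$ and $\xi$.
\end{thm}

\begin{cor}\label{cor}
If $2\le d\le4$ and $\phi$ is smooth, convex and of finite type, then
\[ |\widehat{\sigma^{1/2+it}}(\xi)|\le C(1+|t|)^{d/2}|\xi|^{-d/2}. \]
If $d\ge5$, then \eqref{opt} holds for $\re z\ge(d-2)/4$ and every smooth convex $\phi$.
\end{cor}

These results are sharp (Appendix \ref{app}). If $k\ge4$ is even and $z$ is not an integer, the decay rate $\gamma$ in case (i) cannot be improved, even for convex polynomials. For integers $z\geq 1$ the weight is smooth and \cite{CDMM} applies. Hence \eqref{opt} holds on the whole line $\re z=a$, for all convex $\phi$ of finite type, if and only if $a\ge\max\{1/2,(d-2)/4\}$. Moreover, case (ii) does not extend to $a=1/2$. We do not claim that the power of $1+|t|$ is optimal.

Like \cite{CDMM,LO}, we decompose the integral by the height $h$ above a tangent plane and normalize each piece with John's lemma. We then add two ingredients. The first is a one-dimensional estimate: if $f$ is smooth and nonnegative, a nonstationary oscillatory integral with amplitude $f^z$ decays to order $2a+1$. This replaces the stationary set method. When $2a+1=d/2$ it gives the same bound for every dyadic height, and summing these bounds produces the logarithm in \eqref{LO}.

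The second ingredient removes that loss. At most heights the normalized phase nearly satisfies an Euler identity $XF=F$ for a linear vector field $X$. The errors are summable in $h$, uniformly in the point of tangency. Along the flow of $X$ the Hessian determinant is then nearly an exponential, so it is either small or free of zeros. This can be seen as a uniform multiscale form of Schulz's theorem \cite{Schulz} that a convex function of finite type is asymptotically mixed homogeneous at each point.

\subsection{Restriction, convolution, and maximal estimates}
Let $p_\circ=2(d+2)/(d+4)$, and let $\mathcal M^\rho f(y)=\sup_{r>0}|\int f(y-rw)\,d\sigma^\rho(w)|$.

\begin{thm}\label{appl}
Let $d\ge2$, let $\phi$ be smooth, convex and of finite type, and let $\psi\ge0$. For $f\in\mathcal S(\R^{d+1})$,
\begin{align}
\|\widehat f\|_{L^2(\sigma^{1/(d+2)})}&\le C\|f\|_{p_\circ}, \label{restr}\\
\|f*\sigma^{1/(d+2)}\|_{d+2}&\le C\|f\|_{(d+2)/(d+1)}, \label{conv}\\
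\|\mathcal M^{1/(d+1)}f\|_p&\le C_p\|f\|_p,\qquad p>(d+1)/d. \label{max}
\end{align}
\end{thm}

The Lebesgue exponents are those of the nondegenerate case, and the damping orders are optimal (see \cite{LO}). For analytic $\phi$, Lee and Oh derived \eqref{restr} and \eqref{conv} for $d=2,3$, and \eqref{max} for $2\le d\le4$. Li \cite{Li} proved \eqref{restr} for all smooth surfaces in $\R^3$ with an $\epsilon$ loss, and left open whether the loss is needed for convex surfaces of finite type. Oberlin \cite{Ob} obtained a weak form of \eqref{conv} by geometric methods; see also \cite{G2}.

For $d\ge5$ the usual interpolation argument is unavailable, because \eqref{opt} is false on $\re z=1/2$. We instead majorize $\sigma^\rho$ by a sum whose $j$-th term carries a weight that is smooth on caps of height $2^{-j}$. The constants are uniform enough to give the following.

\begin{cor}\label{poly}
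For every convex polynomial $P$ of degree at most $k$ on $\R^d$,
\[ \int_{\R^d}|\widehat f(x,P(x))|^2\,\HH^{1/(d+2)}P(x)\,dx\le C_{d,k}\|f\|_{p_\circ}^2. \]
\end{cor}

Affine restriction for other classes of polynomials was studied in \cite{CKZ} (homogeneous, $d=2$) and \cite{Stovall} (radial, with nonnegative coefficients).

\subsubsection*{Organization of the paper}
Section \ref{sec:prelim} reduces Theorem \ref{main} to Proposition \ref{piece}, a bound at a single height. Sections \ref{sec:nonst} and \ref{sec:norm} develop the two ingredients above, and Section \ref{sec:proof} proves the proposition. Section \ref{sec:appl} contains the proofs of Theorem \ref{appl} and Corollary \ref{poly}. The examples are in the appendix.

\subsection*{Notation}
We write $\jt=1+|t|$. Constants implicit in $\lesssim$ and $\sim$ may depend on $d,a,k,m_\circ,\psi$ and on bounds for finitely many derivatives of $\phi$. We fix an integer
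\[ n>\max\{2+1/a,\ 2a+1\}, \]
an even $\eta_0\in C_c^\infty((-2,2))$ with $0\le\eta_0\le1$ and $\eta_0=1$ on $[-1,1]$, and a nonnegative $\eta\in C_c^\infty((1/2,2))$ with $\int\eta(s)\,ds/s=1$.

\section{Preliminary reductions}\label{sec:prelim}

We may assume that $|\xi|/\jt$ is large. Write $\xi=(\xi',\xi_{d+1})$ and $C_\phi=1+2\|\nabla\phi\|_\infty$. If $|\xi'|\ge C_\phi|\xi_{d+1}|$, the derivative of $(\xi'\cdot x+\xi_{d+1}\phi)/|\xi'|$ in the direction $\xi'/|\xi'|$ is at least $1/2$. Proposition \ref{nonst} below then gives the bound $(\jt/|\xi|)^{2a+1}$, which implies \eqref{main-est}.

Suppose now that $|\xi'|<C_\phi|\xi_{d+1}|$. Put $\lambda=-\xi_{d+1}$, $v=\xi'/\xi_{d+1}$ and $L=|\lambda|/\jt\geq 1$. Let $\omega$ minimize $\phi(x)+v\cdot x$ over $\overline{B_1}$, and set
\[ \Phi(x)=\phi(x)-\phi(\omega)+v\cdot(x-\omega). \]
Then $\Phi\ge0$ on $\overline{B_1}$, and convexity gives
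\begin{equation}\label{radial}
(x-\omega)\cdot\nabla\Phi(x)\ge\Phi(x).
\end{equation}
For a small constant $h_\circ\in(0,1)$ let $\eta_*(s)=\int_{h_\circ}^\infty\eta(s/h)\,dh/h$. This function is smooth and vanishes for $s\le h_\circ/2$. Given a bounded weight $w$, define
\[ \cI_h[w]=\int e^{i\lambda\Phi}\eta(\Phi/h)\,w\psi\,dx,\qquad \cI_*[w]=\int e^{i\lambda\Phi}\eta_*(\Phi)\,w\psi\,dx. \]
If $w=0$ almost everywhere on $\{x\in B_1:\Phi(x)=0\}$, then
\begin{equation}\label{decomp}
\int e^{i\lambda\Phi}w\psi\,dx=\cI_*[w]+\int_0^{h_\circ}\cI_h[w]\,\frac{dh}h .
\end{equation}
This applies to $w=\HH^z\phi$, since that set is convex and $\HH\phi$ vanishes in its interior. The left side then has modulus $|\widehat{\sigma^z}(\xi)|$.

\begin{prop}\label{piece}
Assume {\rm(i)} or {\rm(ii)} of Theorem \ref{main}, and let $h_\circ$ be small enough. For each $v$ there is a measurable $\varpi\ge0$ with $\int_0^{h_\circ}\varpi(h)\,dh/h\lesssim1$ such that, for $0<h<h_\circ$,
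\begin{align}
|\cI_h[\HH^z\phi]|&\lesssim h^\beta, \label{p1}\\
|\cI_h[\HH^z\phi]|&\lesssim h^\beta\big((Lh)^{-n}+\varpi(h)(Lh)^{-2a-1}\big)\qquad\text{if }Lh\ge1. \label{p2}
\end{align}
The constants are independent of $v,h,\lambda,t$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{radial} and Proposition \ref{nonst} with $X=(x-\omega)\cdot\nabla$, we have $|\cI_*[\HH^z\phi]|\lesssim L^{-2a-1}$. Since $\gamma\le\beta$ and $\gamma\le2a+1<n$, Proposition \ref{piece} bounds the last term of \eqref{decomp} by a multiple of
\[ \int_0^{1/L}h^\gamma\frac{dh}h+\int_{1/L}^\infty h^\gamma(Lh)^{-n}\frac{dh}h+L^{-\gamma}\int_0^{h_\circ}\varpi(h)\frac{dh}h\lesssim L^{-\gamma}. \]
As $|\lambda|\sim|\xi|$, this is \eqref{main-est}.
\end{proof}

\section{Nonstationary phase with degenerate weights}\label{sec:nonst}

This section does not use convexity, and its constants depend only on $d$, $a$ and $n$. Our aim is the following estimate.

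\begin{prop}\label{nonst}
Let $M\ge1$ and $b\in C_c^\infty(B_M)$. Let $U\subset B_{2M}$ be an open set containing the open $M^{-1}$-neighborhood of $\supp b$. Let $F,G\in C^\infty(U)$ be real with $G\ge0$, let $X=(Ax+u)\cdot\nabla$ be a real affine vector field, and let $c\in\R$. Suppose that $\|A\|$, $|u|$, $|c|$ and the $C^{2n}(U)$ norms of $F,G,b$ are at most $M$, and that $XF\ge1/M$ on $\supp b$. Put
\[ \epsilon=\|XG-cG\|_{C^{2n-1}(U)}. \]
If $\mu\in\R$ and $\Lambda:=|\mu|/\jt\ge1$, then
\[ \Big|\int e^{i\mu F}G^zb\,dx\Big|\le CM^C\big(\Lambda^{-n}+\epsilon^a\Lambda^{-2a-1}\big). \]
In particular, with a larger $C$, the integral is at most $CM^C\Lambda^{-2a-1}$.
\end{prop}

\subsection{Powers of a nonnegative function of one variable}
Let $f\ge0$ be smooth on $[-2,2]$, with $|f^{(j)}|\le1$ for $0\le j\le2n$. For $s>0$ set
\[ E_s=\big\{x\in[-1,1]: f(x)\le s^n\ \text{ or }\ f(x)\le s^j|f^{(j)}(x)|\text{ for some }1\le j<n\big\}. \]
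These closed sets increase with $s$, and $E_s=[-1,1]$ for $s\ge1$. For $s\le1$ we have
\begin{equation}\label{offE}
|f^{(j)}|\le s^{-j}f\quad\text{on }[-1,1]\setminus E_s,\qquad 0\le j\le2n.
\end{equation}
Pointwise comparisons between a function and its derivatives are familiar from the study of roots of nonnegative functions \cite{GG,RS}. We need to measure the set where they fail.

\begin{lem}\label{Es}
For all $s>0$, $\int_{E_s}f^a\,dx\lesssim s^{2a+1}$.
\end{lem}

\begin{proof}
We may assume $s\le1/2$. Suppose that $0<f(x)\le s|f'(x)|$. Apply Taylor's formula to the nonnegative number $f(x-2s\operatorname{sgn}f'(x))$. This gives
\[ f(x)\le2s|f'(x)|-f(x)\le\sum_{j=2}^{n-1}\frac{(2s)^j}{j!}|f^{(j)}(x)|+\frac{(2s)^n}{n!}. \]
Thus at each point of $E_s$, either $f\le5s^n$ or $0<f\le5s^j|f^{(j)}|$ for some $2\le j<n$. Points of the first kind contribute $O(s^{na})$, and $na\ge2a+1$.

For the others, fix $2\le j<n$ and a dyadic number $\delta\le1$, and let
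\[ S=\{x\in[-1,1]:\delta/2<|f^{(j)}(x)|\le\delta,\ f(x)\le5s^j\delta\}. \]
Divide $[-1,1]$ into $O(\delta^{-1/n})$ intervals $I$ of length at most $(\delta/8)^{1/n}$. On each $I$, the function $f^{(j)}$ is within $\delta/8$ of a polynomial $q$ of degree less than $n$. The set $\{x\in I:|q|>3\delta/8\}$ contains $S\cap I$ and is a union of $O(1)$ intervals, on which $|f^{(j)}|\ge\delta/4$.

Recall the sublevel set estimate (see \cite{CCW}): if $|g^{(j)}|\ge1$ on an interval, then $|g|\le\alpha$ only on a subset of measure $O(\alpha^{1/j})$. It gives $|S\cap I|\lesssim s$. Therefore
\[ \int_Sf^a\,dx\lesssim(s^j\delta)^a\,s\,\delta^{-1/n}\le s^{2a+1}\delta^{a-1/n}. \]
Since $a>1/n$, we can sum over $\delta$ and $j$.
\end{proof}

\begin{lem}\label{oned}
Let $f\ge0$ be any smooth function on $[-2,2]$, let $b\in C_c^\infty((-1,1))$, and let $\varphi$ be real and smooth on $[-1,1]$. Suppose that $|\varphi'|\ge1/M$ and $\|\varphi'\|_{C^n},\|b\|_{C^n}\le M$. If $\Lambda=|\mu|/\jt\ge1$, then
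\[ \Big|\int e^{i\mu\varphi}f^zb\,dx\Big|\le CM^C\|f\|_{C^{2n}}^a\Lambda^{-2a-1}. \]
\end{lem}

\begin{proof}
By homogeneity we may take $\|f\|_{C^{2n}}=1$. Put $r=1/\Lambda$ and
\[ \zeta=\eta_0(r^n/f)\prod_{j=1}^{n-1}\eta_0(r^jf^{(j)}/f), \]
with $\zeta=0$ where $f=0$. On $[-1,1]$ this smooth function equals $1$ off $E_r$ and vanishes near $E_{r/2}$. By Lemma \ref{Es}, the part of the integral carrying the factor $1-\zeta$ is $O(Mr^{2a+1})$.

From \eqref{offE} with $s=r/2$ we get $|\zeta^{(j)}|\lesssim r^{-j}$ for $j\le n$. By \eqref{offE} and the chain rule, $|(f^z)^{(j)}|\lesssim(\jt/s)^jf^a$ off $E_s$. The derivatives of $\zeta$ vanish off $E_r$, so
\[ |(\zeta f^z)^{(j)}|\lesssim(\jt/s)^nf^a\quad\text{on }[-1,1]\setminus E_s,\qquad j\le n,\quad r/2\le s\le1. \]
Integrate by parts $n$ times, and split the domain into the sets $E_{2s}\setminus E_s$ with $s=r/2,r,2r,\dots$. By Lemma \ref{Es},
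\[ \Big|\int e^{i\mu\varphi}\zeta f^zb\,dx\Big|\lesssim M^C\sum_s(r/s)^n\int_{E_{2s}}f^a\,dx\lesssim M^C\sum_s(r/s)^ns^{2a+1}. \]
The last sum is $O(r^{2a+1})$ because $n>2a+1$.
\end{proof}

\subsection{Proof of Proposition \ref{nonst}}
Let $r=c_0M^{-6}$, with $c_0=c_0(d)>0$ small, and let $\Theta_s$ be the flow of $rX$. Its Jacobian determinant is $e^{rs\tr A}$. Choose $\zeta\in C_c^\infty((-1,1))$ with $\int\zeta=1$. Then
\[ \int e^{i\mu F}G^zb\,dx=\int_{\R^d}\int_{\R}(e^{i\mu F}G^zb)(\Theta_sx)\,e^{rs\tr A}\zeta(s)\,ds\,dx. \]
The inner integral vanishes unless $\Theta_sx\in\supp b$ for some $|s|<1$, so fix such an $x$. On $U$ we have $|Ay+u|\le3M^2$ and $|\nabla XF|\lesssim M^3$. Hence the arc $\{\Theta_sx:|s|\le2\}$ stays in $U$, and $XF\ge1/(2M)$ along it. In particular $x\in B_{2M}$, so it suffices to prove the required bound for the inner integral.

The derivatives of $s\mapsto\Theta_sx$ of positive order are bounded by $1$ on $[-2,2]$. The phase $\varphi(s)=F(\Theta_sx)$ satisfies $\varphi'\ge r/(2M)$. The function $f(s)=G(\Theta_sx)$ satisfies
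\[ f'=rcf+g,\qquad |rc|\le1,\qquad\|g\|_{C^{2n-1}([-2,2])}\lesssim\epsilon. \]
Solving this equation and then differentiating it, we obtain
\[ |f(s)-e^{rcs}f(0)|\le C_1\epsilon,\qquad\|f\|_{C^{2n}([-2,2])}\lesssim f(0)+\epsilon. \]
If $f(0)\le2e^2C_1\epsilon$, Lemma \ref{oned} bounds the inner integral by $CM^C\epsilon^a\Lambda^{-2a-1}$. Otherwise $f\ge f(0)/(2e^2)>0$ and $|f^{(j)}|\lesssim f$ for $j\le n$. Then $|(f^z)^{(j)}|\lesssim\jt^jM^a$, and $n$ integrations by parts give $CM^C\Lambda^{-n}$. \qed

\section{Normalization of convex functions of finite type}\label{sec:norm}

In this section $\phi$ satisfies \eqref{type}. Let $\cP$ be the space of real polynomials $P=P_2+\dots+P_k$, with $P_j$ homogeneous of degree $j$. We give $\cP$ the Euclidean norm of the coefficients. Put $P^*=\sum_j|P_j|$ and
\[ \cN_K=\{Q\in\cP:K^{-1}\le Q^*(y)\le K\text{ for }|y|=1\}. \]
This set is compact and semi-algebraic, and
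\begin{equation}\label{coercive}
Q^*(y)\ge K^{-1}\min\{|y|^2,|y|^k\},\qquad Q\in\cN_K,\quad y\in\R^d.
\end{equation}
For $\omega\in\overline{B_1}$ and $\omega+u\in\overline{B_2}$ let
\[ \Phi_\omega(u)=\phi(\omega+u)-\phi(\omega)-\nabla\phi(\omega)\cdot u, \]
and let $P_\omega\in\cP$ be the Taylor polynomial of $\Phi_\omega$ of degree $k$ at $0$.

\subsection{Normalization at one height}
The next two lemmas are variants of results in \cite{BNW,CDMM} and \cite[Section 4]{LO}. We include proofs because we need a particular form of the normalization.

\begin{lem}\label{comp}
For $|u|\le1$ we have $\Phi_\omega(u)\sim P^*_\omega(u)$.
\end{lem}

\begin{proof}
By \eqref{type}, $P_\omega^*(u)\ge m_\circ|u|^k$, so Taylor's formula gives $\Phi_\omega\lesssim P^*_\omega$. The function $s\mapsto\Phi_\omega(su)$ is nonnegative and increasing on $[0,1]$. By equivalence of norms on polynomials in $s$,
\[ P^*_\omega(u)\lesssim\sup_{0\le s\le1}|P_\omega(su)|\le\Phi_\omega(u)+C|u|^{k+1}. \]
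For small $|u|$ the last term is absorbed by the left side. For the remaining $u$, monotonicity along rays gives $\Phi_\omega(u)\gtrsim1$.
\end{proof}

\begin{lem}\label{norm}
There are $K,R\ge1$ such that the following hold for $\omega\in\overline{B_1}$ and $0<h\le h_\circ$, provided that $h_\circ$ is small. Call a matrix $T$ \emph{adapted to $(\omega,h)$} if $Q:=h^{-1}P_\omega\circ T\in\cN_K$.
\begin{enumerate}
\item[(a)] There is an upper triangular adapted matrix.
\item[(b)] Every adapted $T$ is invertible, with $\|T\|\lesssim h^{1/k}$ and $\|T^{-1}\|\lesssim h^{-1/2}$. Moreover, $\{\Phi_\omega\le4h\}\subset TB_R$ and $TB_{2R}\subset B_{1/4}$.
\item[(c)] For adapted $T$ and every $N$, the function $F=h^{-1}\Phi_\omega\circ T$ satisfies $\|F-Q\|_{C^N(B_{2R})}\lesssim_Nh^{1/k}$ and $\|F\|_{C^N(B_{2R})}\lesssim_N1$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $\Omega=\{|u|\le1:\Phi_\omega(u)\le h,\ \Phi_\omega(-u)\le h\}$ is a symmetric convex body. By Lemma \ref{comp}, it lies in $B_{1/2}$ and $P^*_\omega\sim h$ on its boundary. John's lemma gives a matrix $T$ with $TB_1\subset\Omega\subset T\overline{B_{\sqrt d}}$. Hence $P^*_\omega(Ty)\sim h$ for $|y|=1$, which fixes $K$. Multiplying $T$ on the right by an orthogonal matrix, we can make it upper triangular. This proves (a).

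The norm bounds in (b) follow from $m_\circ\min\{|u|^2,|u|^k\}\le P^*_\omega(u)\lesssim|u|^2+|u|^k$. If $\Phi_\omega(Ty)\le4h$, then $|Ty|\le1$ by Lemma \ref{comp} and convexity. So $Q^*(y)\lesssim1$, and \eqref{coercive} gives $|y|<R$ for a constant $R$. The last inclusion holds once $h_\circ$ is decreased.

Finally, by Taylor's formula each derivative of $F-Q$ on $B_{2R}$ is $O(h^{-1}\|T\|^{k+1})$. This proves (c).
\end{proof}

\subsection{Approximate homogeneity at most heights}
We now let $h$ vary. As in \cite{BGZZ,LO}, we use the fact that the members of a definable family change monotonicity a bounded number of times. We apply it only to Taylor polynomials, so $\phi$ need not be analytic.

\begin{prop}\label{euler}
Let $\omega\in\overline{B_1}$. For $0<h<h_\circ$ there are matrices $T_h$ adapted to $(\omega,h)$, matrices $A_h$ with $\|A_h\|\lesssim1$, and a measurable function $\epsilon(h)>0$ such that $F_h=h^{-1}\Phi_\omega\circ T_h$ and $X_h=A_hy\cdot\nabla$ satisfy
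\begin{gather}
X_hF_h\ge1/4\quad\text{on }B_{2R}\cap\{F_h\ge1/2\}, \label{e1}\\
\|X_hF_h-F_h\|_{C^{2n+1}(B_{2R})}\lesssim\epsilon(h), \label{e2}\\
\int_0^{h_\circ}\epsilon(h)^a\,\frac{dh}h\lesssim1. \label{e3}
\end{gather}
All bounds are uniform in $\omega$.
\end{prop}

The proof uses the following standard facts (see \cite[Chapters 2, 3, 6, 7]{vdD} and \cite[Chapter 2]{BCR}).
\begin{enumerate}
\item[(S1)] A set defined by a first order formula from semi-algebraic data is semi-algebraic.
\item[(S2)] A semi-algebraic family of nonempty sets has a semi-algebraic choice function.
\item[(S3)] In a semi-algebraic family of subsets of $\R$, the number of connected components is bounded. In a semi-algebraic family of functions on an interval, each member is $C^1$ and monotone on the components of the complement of a set of boundedly many points.
\item[(S4)] A semi-algebraic function $\Gamma:(0,1)\to\R$ is $O(s^{-C})$ as $s\to0$, for some $C$.
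\end{enumerate}

\begin{proof}
Let $\mathcal U$ be the space of upper triangular matrices. We first claim that
\begin{equation}\label{inj}
\|A\|\lesssim\|Ay\cdot\nabla Q\|,\qquad A\in\mathcal U,\quad Q\in\cN_K.
\end{equation}
By compactness it is enough to show that $Ay\cdot\nabla Q=0$ forces $A=0$. In that case each $Q_j$, and hence $Q^*$, is invariant under $e^{sA}$. By \eqref{coercive}, $e^{sA}$ is bounded for $s\in\R$. The eigenvalues of $A$ are real, so they vanish. Then $e^{sA}$ is a bounded polynomial in $s$, and $A=0$.

Let $\cP_\circ$ be the set of $P\in\cP$ such that for every $h\in(0,h_\circ)$ some $T\in\mathcal U$ satisfies $h^{-1}P\circ T\in\cN_K$. It contains every $P_\omega$ by Lemma \ref{norm}. By (S1) and (S2), $\cP_\circ$ is semi-algebraic, and we can choose such a matrix $T_h=T(P,h)$ semi-algebraically in $(P,h)$. It is invertible by the definition of $\cN_K$. Put $Q_h=h^{-1}P\circ T_h$ and
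\[ e(P,h)=\|h\,\partial_hQ_h\| \]
where $h\mapsto T_h$ is differentiable. Set $e(P,h)=1$ at the finitely many other $h$. The function $e$ is semi-algebraic. The coefficients of $Q_h$ are bounded, so by (S3) they have uniformly bounded variation in $h$. Thus
\begin{equation}\label{BV}
\int_0^{h_\circ}e(P,h)\,\frac{dh}h\le C_2,\qquad P\in\cP_\circ.
\end{equation}

We need the same bound for a possibly small power of $e$. For $0<s<1$ let $E(P,s)=\{h:e(P,h)>s\}$ and
\[ \Gamma(s)=\sup\big(\{1\}\cup\{h_2/h_1:P\in\cP_\circ,\ h_1\le h_2,\ [h_1,h_2]\subset E(P,s)\}\big). \]
By \eqref{BV}, $\Gamma(s)\le e^{C_2/s}<\infty$. The function $\Gamma$ is nonincreasing and semi-algebraic, so (S4) improves this to $\Gamma(s)\le Cs^{-C}$. By (S3), $E(P,s)$ has boundedly many components. Hence $\int_{E(P,s)}dh/h\lesssim\log(2/s)$, and
\begin{equation}\label{power}
\int_0^{h_\circ}\min\{1,e(P,h)\}^a\,\frac{dh}h=\int_0^1as^{a-1}\int_{E(P,s)}\frac{dh}h\,ds\lesssim1.
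\end{equation}

Now take $P=P_\omega$ and $\epsilon(h)=\min\{1,e(P,h)\}+h^{1/k}$. Then \eqref{e3} follows from \eqref{power}. Let $c_1\in(0,1)$ be a small constant. If $\epsilon(h)\le c_1$, put $A_h=hT_h^{-1}\partial_hT_h\in\mathcal U$. The chain rule gives
\[ h\,\partial_hQ_h=A_hy\cdot\nabla Q_h-Q_h. \]
So $\|A_h\|\lesssim1$ by \eqref{inj}, and \eqref{e2} follows from Lemma \ref{norm}(c). For $c_1$ small, \eqref{e2} implies \eqref{e1}. If $\epsilon(h)>c_1$, let $A_h$ be the identity. Then \eqref{e2} follows from Lemma \ref{norm}(c), and \eqref{e1} from the convexity inequality $y\cdot\nabla F_h\ge F_h$.
\end{proof}

\section{Proof of Proposition \ref{piece}}\label{sec:proof}

We return to the notation of Section \ref{sec:prelim}. For an invertible matrix $T$ put
\[ F(y)=h^{-1}\Phi(\omega+Ty),\qquad b(y)=\eta(F(y))\,\psi(\omega+Ty). \]
Since $\HH\phi(\omega+Ty)=h^d|\det T|^{-2}\HH F(y)$, we have
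\begin{equation}\label{rescale}
|\cI_h[\HH^z\phi]|=h^{ad}|\det T|^{1-2a}\,|\mathcal J|,\qquad\mathcal J=\int e^{i\lambda hF}\,(\HH F)^z\,b\,dy.
\end{equation}
An Euler identity for $F$ passes to its Hessian determinant. Indeed, if $X=Ay\cdot\nabla$, then $D^2(XF)=X(D^2F)+A^{\mathsf T}D^2F+(D^2F)A$. Jacobi's formula therefore gives
\begin{equation}\label{jacobi}
X\HH F-(d-2\tr A)\HH F=\tr\big(\operatorname{adj}(D^2F)\,D^2(XF-F)\big).
\end{equation}

\subsection{The finite type case}\label{sec:ft}
Suppose first that $|\omega|=1$. By minimality, $\nabla\Phi(\omega)\cdot(x-\omega)\ge0$ on $\overline{B_1}$. Lemma \ref{norm}(b) then gives $\Phi(x)\ge\Phi_\omega(x-\omega)>4h$ on $B_{1/2}$, so $\cI_h[w]=0$ for every $w$.

If $|\omega|<1$, then $\Phi(\omega+u)=\Phi_\omega(u)$. Take $T=T_h$ from Proposition \ref{euler}. By Lemma \ref{norm}(b), $h^{d/2}\lesssim|\det T|\lesssim h^{d/k}$, and hence
\[ h^{ad}|\det T|^{1-2a}\lesssim h^\beta. \]
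Also $\supp b\subset B_R$, and $F$, $\HH F$, $b$ have bounded derivatives on $B_{2R}$. This gives \eqref{p1}. Now apply Proposition \ref{nonst} with $G=\HH F$, $X=X_h$, $c=d-2\tr A_h$, $\mu=\lambda h$ and $M\sim1$. By \eqref{e1}, \eqref{e2} and \eqref{jacobi},
\[ |\mathcal J|\lesssim(Lh)^{-n}+\epsilon(h)^a(Lh)^{-2a-1},\qquad Lh\ge1. \]
In view of \eqref{e3}, this is \eqref{p2} with $\varpi=\epsilon^a$.

\subsection{General convex functions and $a>1/2$}
Choose $h_\circ$ with $(2d+1)h_\circ^{2/5}<1/2$. Let $\mathcal K=\{x\in\overline{B_1}:\Phi(x)\le5h\}$, a convex set containing $\omega$, and let $D$ be its diameter. We may assume that $\Phi(x_0)\le2h$ for some $x_0\in B_{1/2}$, since otherwise $\cI_h=0$. As $\Phi\ge0$ on $B_1$, for $|u|<1/2$ we have
\[ \Phi(x_0+u)\le\Phi(x_0+u)+\Phi(x_0-u)\le4h+C|u|^2. \]
So $\mathcal K$ contains a ball of radius $\sim h^{1/2}$, and by convexity $|\mathcal K|\gtrsim Dh^{(d-1)/2}$.

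By John's lemma there is a matrix $T$ such that $\Omega=T^{-1}(\mathcal K-\omega)$ contains a ball of radius $1$ and lies in the concentric closed ball of radius $d$. Then $\supp b\subset\Omega\subset\overline{B_{2d}}$, $\|T\|\le D/2\le1$, and $|\det T|\sim|\mathcal K|$. Therefore
\begin{equation}\label{gain}
h^{ad}|\det T|^{1-2a}\lesssim h^{d/2}(h^{1/2}/D)^{2a-1}\lesssim h^{d/2}.
\end{equation}

\subsubsection*{The case $D\le h^{2/5}$}
Here $\omega\in B_1$, so $\nabla\Phi(\omega)=0$. On $B_{2d+1}$, the function $F$ differs from a quadratic form by $O(h^{-1}\|T\|^3)=O(h^{1/5})$ in $C^{2n+2}$. The form has bounded coefficients, because $0\le F\le5$ on a unit ball in $\Omega$. Thus $\|F\|_{C^{2n+2}(B_{2d+1})}\lesssim1$, and \eqref{p1} follows.

For $X=\frac12y\cdot\nabla$ we have $XF\ge F/2$ and $\|XF-F\|_{C^{2n+1}(B_{2d+1})}\lesssim h^{1/5}$. Proposition \ref{nonst} and \eqref{jacobi} give \eqref{p2} with $h^{a/5}$ in place of $\varpi(h)$.

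\subsubsection*{The case $D>h^{2/5}$}
Now \eqref{gain} gains a factor $h^{(2a-1)/10}$, so we can afford a small power loss in $\mathcal J$. Let $N\ge2n+2$ be a large integer and $r=h^{1/N}$. Since $\|T\|\le1$, the function $F$ is defined on the $1$-neighborhood of $\Omega$.

For $y_0\in\Omega$ consider $g(w)=F(y_0+rw)$ on $B_1$. Its derivatives of order $N$ are $O_N(h^{-1}r^N)=O_N(1)$. By convexity of $\Omega$, we have $0\le g\le5$ on a ball of radius $1/(2d)$ inside $B_1$. The Taylor polynomial of $g$ of degree $N-1$ is thus $O_N(1)$ on that ball, so its coefficients are $O_N(1)$. Hence $\|g\|_{C^N(B_1)}\lesssim_N1$. If $U$ is the $r$-neighborhood of $\Omega$, it follows that
\[ \|F\|_{C^{2n+2}(U)}\lesssim_Nr^{-2n-2}. \]
Proposition \ref{nonst} now applies with $X=y\cdot\nabla$ and $M=C_Nr^{-C}$, where the exponent $C$ does not depend on $N$. Together with the trivial bound, it gives
\[ |\mathcal J|\lesssim_Nh^{-C'/N}\min\{1,(Lh)^{-2a-1}\}, \]
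with $C'$ independent of $N$. Fix $N$ so that $C'/N\le(2a-1)/20$.

In both cases we obtain \eqref{p1} and \eqref{p2} with $\varpi(h)=h^{a/5}+h^{(2a-1)/20}$. \qed

\section{Proof of Theorem \ref{appl}}\label{sec:appl}

In this section $\phi$ satisfies \eqref{type}, and $K,R,h_\circ$ are as in Lemma \ref{norm}.

\subsection{Regularized weights}

\begin{lem}\label{weights}
There are smooth positive functions $W_0\ge W_1\ge\cdots$ on $B_1$ with $\HH\phi\lesssim W_j\lesssim1$ such that, for each $\psi\in C_c^\infty(B_{1/2})$ and $|\xi_{d+1}|\le2^{j+1}$,
\begin{equation}\label{disp}
\Big|\int e^{-i(\xi'\cdot x+\xi_{d+1}\phi)}\,W_j^{1/2+it}\psi\,dx\Big|\lesssim\jt^{d+1}2^{jd/2}|\xi|^{-d}.
\end{equation}
The constants are independent of $j$.
\end{lem}

\begin{proof}
\emph{Step 1: a weight at one height.} For $x\in B_1$ and $0<h\le h_\circ$ set
\[ V_h(x)=\int_{|u|\le1}\eta_0(\Phi_x(u)/h)\,du,\qquad U_h=h^dV_h^{-2}. \]
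Let $T$ be adapted to $(x,h)$, and let $F=h^{-1}\Phi_x\circ T$. By Lemma \ref{norm}, $V_h(x)\sim|\det T|\gtrsim h^{d/2}$ and $\HH F(0)\lesssim1$. Hence $\HH\phi\lesssim U_h\lesssim1$. For $y$ near $0$,
\[ V_h(x+Ty)=|\det T|\int_{B_R}\eta_0\big(F(y+w)-F(y)-\nabla F(y)\cdot w\big)\,dw. \]
So Lemma \ref{norm}(c) gives
\begin{equation}\label{logU}
\big|\partial_y^\alpha\log U_h(x+Ty)\big|_{y=0}\lesssim_\alpha1,\qquad|\alpha|\ge1.
\end{equation}

Next let $S$ be adapted to $(\omega,h)$, let $x=\omega+Sy\in B_1$ with $y\in B_R$, and let $T$ be adapted to $(x,h')$. Lemma \ref{norm}(c), applied to $h^{-1}\Phi_\omega\circ S$ at $y$, shows that $P_x^*(S\theta)\lesssim h$ for $|\theta|=1$. By \eqref{coercive},
\[ \|T^{-1}S\|\lesssim\vartheta(h/h'),\qquad\vartheta(s):=\max\{s^{1/2},s^{1/k}\}. \]
Combining this with \eqref{logU} and $V_{h'}(x)\sim|\det T|$, we get
\begin{align}
|\partial_y^\alpha\log U_{h'}(\omega+Sy)|&\lesssim_\alpha\vartheta(h/h')^{|\alpha|},&&|\alpha|\ge1, \label{logU2}\\
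U_{h'}(\omega+Sy)&\lesssim h^d|\det S|^{-2},&&h'\sim h. \label{sizeU}
\end{align}

\emph{Step 2: a monotone family.} Let $h_\ell=2^{-\ell}h_\circ$ and define
\[ W_j(x)=\int_0^\infty\prod_{\ell=0}^j\eta_0\big(s/U_{h_\ell}(x)\big)\,ds. \]
Then $W_{j+1}\le W_j$. With $m_j=\min_{\ell\le j}U_{h_\ell}$ we have $m_j\le W_j\le2m_j$, so $\HH\phi\lesssim W_j\lesssim1$. The integrand and its derivatives in $x$ vanish for $s\ge2m_j(x)$. The functions $\tau\mapsto\eta_0(se^{-\tau})$ have derivatives bounded uniformly in $s>0$. By \eqref{logU2} and the Leibniz rule,
\[ |\partial_y^\alpha W_j(\omega+Sy)|\lesssim_\alpha W_j(\omega+Sy)\Big(\sum_{\ell\le j}\vartheta(h/h_\ell)\Big)^{|\alpha|}. \]
If $h_j\le h\le h_\circ$, the sum is $O((2^jh)^{1/2})$, and $h_\ell\sim h$ for some $\ell\le j$. Using \eqref{sizeU}, we obtain for such $h$
\begin{equation}\label{Wder}
|\partial_y^\alpha W_j^{1/2+it}(\omega+Sy)|\lesssim_\alpha h^{d/2}|\det S|^{-1}\big(\jt(2^jh)^{1/2}\big)^{|\alpha|}.
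\end{equation}
In the same way, \eqref{logU} and the bound $\|T^{-1}\|\lesssim h^{-1/2}$ give
\begin{equation}\label{Wder2}
|\partial_x^\alpha W_j^{1/2+it}|\lesssim_\alpha(\jt2^{j/2})^{|\alpha|}.
\end{equation}

\emph{Step 3: the decay.} We may assume that $|\xi|2^{-j/2}$ is large. If $|\xi'|\ge C_\phi|\xi_{d+1}|$, then \eqref{disp} follows from \eqref{Wder2} after $d$ integrations by parts. Otherwise we use \eqref{decomp} with $w=W_j^{1/2+it}$. This is allowed because $\omega$ is the only zero of $\Phi$ in $\overline{B_1}$. By \eqref{radial}, the term $\cI_*[w]$ is also handled by $d$ integrations by parts. For the other term we may assume $|\omega|<1$, as in Section \ref{sec:ft}.

Put $\bar h=2^{j+2}\lambda^{-2}$, so that $h_j\le\bar h\le h_\circ$. Lemma \ref{norm}(b) and \eqref{Wder} with $\alpha=0$ give
\[ \int_0^{\bar h}|\cI_h[w]|\,\frac{dh}h\le\int_{\{\Phi\le2\bar h\}}W_j^{1/2}|\psi|\,dx\lesssim\bar h^{d/2}. \]
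For $\bar h\le h\le h_\circ$, change variables $x=\omega+Sy$ with $S$ adapted to $(\omega,h)$. The phase becomes $\lambda hF$, and \eqref{radial} gives $|\nabla F|\ge1/(2R)$ on the support of the amplitude. By \eqref{Wder} and $d+1$ integrations by parts,
\[ |\cI_h[w]|\lesssim\jt^{d+1}h^{d/2}(\bar h/h)^{(d+1)/2}. \]
Integrating against $dh/h$ gives $O(\jt^{d+1}\bar h^{d/2})$, which proves \eqref{disp}.
\end{proof}

\subsection{A majorant of the damped measure}
Let $\rho>0$ and $\psi\ge0$. Choose an even Schwartz function $\chi\ge0$ on $\R$ with $\int\chi=1$ and $\supp\widehat\chi\subset[-1,1]$. For $(x,s)\in\R^d\times\R$ put
\[ \chi_j(x,s)=2^j\chi\big(2^j(s-\phi(x))\big),\qquad\mu_J=(\HH^\rho\phi)\,\psi\,\chi_J. \]
As $J\to\infty$, $\mu_J\to\sigma^\rho$ against bounded continuous functions. Since $W_j\le W_{j-1}$ and $\chi_{j-1}\ge0$, telescoping gives
\begin{equation}\label{tele}
C^{-1}\mu_J\le W_J^\rho\psi\chi_J\le W_0^\rho\psi\chi_0+\sum_{\ell=1}^JW_\ell^\rho\psi\,(\chi_\ell-\chi_{\ell-1}).
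\end{equation}

The function $m(\tau)=\widehat\chi(\tau)-\widehat\chi(2\tau)$ vanishes to second order at $0$. For $l\ge0$ define $\theta_l$ by
\[ \widehat{\theta_l}(\tau)=4^lm(2^{-l}\tau)\big(\eta_0(\tau)-\eta_0(2\tau)\big). \]
The $\theta_l$ are real and form a bounded set in $\mathcal S(\R)$, and $\widehat{\theta_l}$ is supported in $1/2\le|\tau|\le2$. We have
\[ m(2^{-\ell}\tau)=m(2^{-\ell}\tau)\eta_0(\tau)+\sum_{j=1}^\ell4^{-(\ell-j)}\widehat{\theta_{\ell-j}}(2^{-j}\tau), \]
and the first term on the right is $O(4^{-\ell})$ in $\mathcal S(\R)$. Inserting this in \eqref{tele}, we obtain
\begin{equation}\label{major}
0\le\mu_J\le C'\mathcal E+C\sum_{l\ge0}4^{-l}\sum_{j=1}^{J-l}K^\rho_{j,l},
\end{equation}
where $\mathcal E(x,s)=(1+|x|+|s|)^{-d-2}$ and
\[ K^z_{j,l}(x,s)=W_{j+l}^z(x)\,\psi(x)\,2^j\theta_l\big(2^j(s-\phi(x))\big). \]

For $\re z=0$ we clearly have
\begin{equation}\label{K0}
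|K^z_{j,l}|\lesssim2^j\mathcal E,\qquad\|K^z_{j,l}\|_1\lesssim1.
\end{equation}
The Fourier transform
\begin{equation}\label{Khat}
\widehat{K^z_{j,l}}(\xi)=\widehat{\theta_l}(2^{-j}\xi_{d+1})\int e^{-i(\xi'\cdot x+\xi_{d+1}\phi)}W_{j+l}^z\psi\,dx
\end{equation}
is supported in $2^{j-1}\le|\xi_{d+1}|\le2^{j+1}$. Applying \eqref{disp} with the cutoffs $\psi$, $x_1\psi,\dots,x_d\psi$ and $\phi\psi$, we get
\begin{equation}\label{K1}
|\widehat{K^z_{j,l}}(\xi)|+|\nabla\widehat{K^z_{j,l}}(\xi)|\lesssim\jt^{d+1}2^{(j+l)d/2}|\xi|^{-d},\qquad z=\tfrac12+it.
\end{equation}

\subsection{The three estimates}
It suffices to prove \eqref{restr}--\eqref{max} for $\mu_J$, uniformly in $J$. In \eqref{conv} and \eqref{max} we may take $f$ to be nonnegative and continuous with compact support, and pass to the limit by Fatou's lemma. We can therefore replace $\mu_J$ by the right side of \eqref{major}. The term $\mathcal E$ is handled by the Hausdorff--Young inequality, Young's inequality and the Hardy--Littlewood maximal theorem, respectively. To the rest we apply the classical interpolation arguments (see \cite{Stein}) in the strip $0\le\re z\le1/2$. In each case the loss in $l$ is at most $2^l$, which the factor $4^{-l}$ absorbs.

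\subsubsection*{Proof of \eqref{restr}}
Let $\rho=1/(d+2)$, and let $S^z_{j,l}(\tau)$ be convolution on $\R^d$ with $\widehat{K^z_{j,l}}(\cdot,\tau)$. It vanishes unless $|\tau|\sim2^j$. For $\re z=0$ it is uniformly bounded on $L^2$, by \eqref{Khat}. For $\re z=1/2$, its $L^1\to L^\infty$ norm is $O(\jt^{d+1}2^{(l-j)d/2})$, by \eqref{K1}. Analytic interpolation gives $\|S^\rho_{j,l}(\tau)\|_{p_\circ\to p_\circ'}\lesssim2^{(l-j)d/(d+2)}$. Hence
\[ \sum_{j,l}4^{-l}\Big|\int|\widehat f|^2K^\rho_{j,l}\Big|\lesssim\iint\frac{\|f(\cdot,\tau)\|_{p_\circ}\|f(\cdot,\tau')\|_{p_\circ}}{|\tau-\tau'|^{d/(d+2)}}\,d\tau\,d\tau'\lesssim\|f\|_{p_\circ}^2. \]
The last step is the Hardy--Littlewood--Sobolev inequality, as $2/p_\circ+d/(d+2)=2$.

\subsubsection*{Proof of \eqref{conv}}
Let $\rho=1/(d+2)$ and $p=(d+2)/(d+1)$. Convolution with $K^z_{j,l}$ has $L^1\to L^\infty$ norm $O(2^j)$ for $\re z=0$. It has $L^2\to L^2$ norm $O(\jt^{d+1}2^{(l-j)d/2})$ for $\re z=1/2$. Interpolation gives
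\[ \|f*K^\rho_{j,l}\|_{p'}\lesssim2^{ld/(d+2)}\|f\|_p. \]
The multipliers are supported in $|\xi_{d+1}|\sim2^j$, and $1<p<2<p'$. So the Littlewood--Paley inequality in the last variable gives the same bound for the sum over $j$. We then sum over $l$.

\subsubsection*{Proof of \eqref{max}}
Let $\rho=1/(d+1)$, and let $\mathcal M^z_{j,l}$ be the maximal operator formed with the dilates of $K^z_{j,l}$. For $\re z=0$, \eqref{K0} shows that it is of weak type $(1,1)$ with norm $O(2^j)$ and is uniformly bounded on $L^\infty$. Its norm on $L^q$ is therefore $O(2^{j/q})$ for $1<q<\infty$.

For $\re z=1/2$ we use the inequality
\[ \sup_{r>0}|g(r)|^2\le2\Big(\int_0^\infty|g|^2\frac{dr}r\Big)^{1/2}\Big(\int_0^\infty|rg'|^2\frac{dr}r\Big)^{1/2}. \]
With Plancherel's theorem and \eqref{K1}, it bounds the norm of $\mathcal M^z_{j,l}$ on $L^2$ by $O(\jt^{d+1}2^{(l-j)d/2+j/2})$. Linearizing the supremum and interpolating, we find
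\[ \|\mathcal M^\rho_{j,l}\|_{p\to p}\lesssim2^{\frac{ld}{d+1}}\,2^{-j\frac{d-1}{d+1}(1-\frac1q)},\qquad\frac1p=\frac{d-1}{(d+1)q}+\frac1{d+1}. \]
After multiplication by $4^{-l}$ this is summable in $j$ and $l$. We obtain \eqref{max} for $(d+1)/d<p<d+1$. Larger $p$ follow by interpolation with the trivial $L^\infty$ bound. \qed

\subsection{Proof of Corollary \ref{poly}}
After a shear and a translation in $\R^{d+1}$ we may assume $P\in\cP$, so that $P\ge0$. The proof of Lemma \ref{comp}, now without remainder, gives $P\sim_kP^*$ on $\R^d$. Recall that a convex function on $\R^d$ which is constant on a line is constant on every parallel line. So if $P^*$ vanishes at a nonzero point, then $\HH P\equiv0$ and there is nothing to prove.

Otherwise, the proof of Lemma \ref{norm}(a) gives for \emph{every} $h>0$ a matrix $T_h$ with $Q_h=h^{-1}P\circ T_h\in\cN_K$, where $K=K(d,k)$. A convex $Q\in\cN_K$ is not affine on any line. Otherwise, being nonnegative, it would be constant on that line and vanish on the parallel line through $0$. By compactness, all convex $Q\in\cN_K$ satisfy \eqref{type} with the same $m_\circ$. Thus \eqref{restr} holds uniformly for $\phi=Q_h$, with a fixed $\psi\ge\mathbf 1_{B_{1/4}}$.

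Now change variables by $(y,s)\mapsto(T_hy,hs)$. The squares of both sides of \eqref{restr} scale by the same factor $(h|\det T_h|)^{-d/(d+2)}$. This gives the desired estimate with the integral restricted to $T_hB_{1/4}$. By \eqref{coercive}, each point of $\R^d$ lies in this set for all large $h$, and Fatou's lemma completes the proof. \qed

\appendix

\section{Sharpness of Theorem \ref{main}}\label{app}

We take $\phi(x)=g(|x|)$, so that $\HH\phi=g''(r)(g'(r)/r)^{d-1}$ with $r=|x|$. We let $\psi\ge0$ be radial and $\xi=(0,\lambda)$.

\subsubsection*{The exponent $\beta$}
Let $g(r)=r^\ell$ with $\ell\ge2$ even, so that $\phi$ has type at most $\ell$. Let $\psi=1$ near $0$. The substitution $u=r^\ell$ gives
\[ \widehat{\sigma^z}(0,\lambda)=c_z\int_0^\infty e^{-i\lambda u}u^{\nu-1}b(u)\,du,\qquad\nu=zd+(1-2z)d/\ell, \]
where $c_z\ne0$ and $b\in C_c^\infty$ equals $1$ near $0$. As $\lambda\to\infty$ this is asymptotic to $c_z\Gamma(\nu)(i\lambda)^{-\nu}$, with $\Gamma$ now Euler's function. The choices $\ell=2$ and $\ell=k$ show that the decay rate cannot exceed $\beta$.

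\subsubsection*{The exponent $2a+1$}
The failure of \eqref{opt} for $z=1/2$ and $d\ge5$ goes back to \cite{CDMM}, and the following example is close to \cite[Remark 5.3]{LO}. Let $g''(r)=(r^2-1/16)^2$ and $g(0)=g'(0)=0$. Then $\phi$ is a convex polynomial of type at most $4$. Let $\psi$ be supported near the sphere $|x|=1/4$ and positive on it. With $u=g(r)$ and $u_0=g(1/4)$,
\[ \widehat{\sigma^z}(0,\lambda)=\int e^{-i\lambda u}|u-u_0|^{2z}b(u)\,du,\qquad b\in C_c^\infty,\quad b(u_0)\ne0. \]
As $\lambda\to\infty$ this equals
\[ -2\sin(\pi z)\,\Gamma(2z+1)\,b(u_0)\,e^{-i\lambda u_0}\lambda^{-2z-1}+O(\lambda^{-2a-2}). \]
So the decay rate cannot exceed $2a+1$ unless $z$ is an integer.

\subsubsection*{The finite type condition at $z=1/2$}
Flat counterexamples were found in \cite{CZ}, and we record one for completeness. Let $g(r)=e^{-4/r}$, so that $\phi$ is smooth and convex on $\overline{B_2}$. Let $\psi=1$ near $0$. Then $\HH\phi\sim\phi^dr^{-3d-1}$ near the origin, and
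\[ \sigma^{1/2}(\{\phi\le h\})\sim h^{d/2}(\log(1/h))^{(d-1)/2},\qquad h\to0. \]
Choose $\zeta\in C_c^\infty(\R)$ with $\zeta\ge\mathbf 1_{[0,1]}$ on $[0,\infty)$. Modify it on $(-\infty,0)$ so that its moments of order at most $d$ vanish. If \eqref{opt} held for $z=1/2$, then, since $\phi\ge0$,
\[ \sigma^{1/2}(\{\phi\le h\})\le\int\zeta(\phi/h)\,d\sigma^{1/2}\lesssim\int|\widehat\zeta(\tau)|\,|\tau/h|^{-d/2}\,d\tau\lesssim h^{d/2}. \]
This is a contradiction.

\end{document}
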